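# Agnostic tomography of matrix product states from linearly many copies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how many copies of an arbitrary, possibly mixed, state of $n$ qudits a polynomial-time algorithm needs in order to approximate it as well as the best matrix product state of bond dimension $D$. We show that $O(ndD^2/\epsilon^6)$ copies suffice, where $d$ is the local dimension and $\epsilon$ is the excess infidelity. The dependence on $n$, $d$ and $D$ is optimal. The algorithm also produces a classical model that predicts the fidelity with every such matrix product state, so it reduces any proper learner for these states to the same number of copies. A variant gives polynomial-time tomography of matrix product density operators in Hilbert–Schmidt norm. The method is a single sweep along the chain. At each bond the data are transferred to a gauge-averaged coherent state and measured by heterodyning, and the same copies are then used at the next bond.

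## 1. Introduction and summary of results

Matrix product states (MPS) describe a chain of $n$ qudits with about $ndD^2$ parameters. Their tomography goes back to [1, 2], where the state is reconstructed in polynomial time by disentangling one site after another. Laboratory states are mixed and are not exactly of this form, which motivates *agnostic tomography* [3]. Given copies of an arbitrary state $\rho$, the task is to find a vector $\hat\psi$ such that

$$
\langle\hat\psi|\rho|\hat\psi\rangle\ \ge\ \max_{\phi\in\mathrm{MPS}(D)}\langle\phi|\rho|\phi\rangle-\epsilon. \tag{1}
$$

The learner is called *proper* if $\hat\psi$ must itself have bond dimension $D$.

Without a limit on time, classical shadows [4] and a covering argument solve this problem with a number of copies nearly linear in $n$. The known efficient algorithms are much more expensive. The first is due to Bakshi et al. [5]. Lin, Chia and Hung [6] put its cost at $\tilde O(n^9)$ copies, improved this to $\tilde O(n^7d^4D^{12}/\epsilon^{12})$ for periodic MPS, and proved a lower bound $\Omega(nd/\epsilon)$. Later work with polynomial copy complexity treats general graphs [7], proper learning [8] and states of bounded extent [9]. Product states are studied in [5, 10]. We know of no earlier polynomial-time algorithm with a copy count linear in $n$ that works for all $\rho$, even when $D=1$. For matrix product density operators the situation is similar: nearly linear copy bounds are known [11], but their estimators act on exponentially large matrices.

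The obstacle is that each of the $n$ bonds has to be resolved to accuracy about $1/n$, and the state seen at one bond depends on the choices made at all earlier bonds. Using fresh copies at each bond therefore costs at least order $n^2$. Reusing copies requires their disturbance to accumulate linearly in probability, rather than linearly in amplitude.

Our approach is related to the asymptotic theory of quantum Markov chains of Girotti, Kiukas and Guţă [12]. They show that the frame of the bond space is a gauge variable, and that the observable model is locally a family of coherent states averaged over the residual gauge group. A similar picture appears here at each bond of an inhomogeneous chain, at finite sample size, with a full unitary group in place of their finite stabiliser. A quantum Markov chain with a bosonic memory writes the local marginal into a gauge-averaged coherent state. Heterodyning the memory estimates the marginal and selects a gauge at random. We keep that gauge as the frame of the next bond, and in this frame the copies are almost undisturbed.

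### 1.1. Summary of results

The following statements are informal. Each algorithm runs in time polynomial in $n,d,D,1/\epsilon$, apart from the learner invoked in Result 3.

**Result 1. (Uniform approximation)** *From $O(ndD^2/\epsilon^6)$ copies of any state $\rho$ one can compute a matrix product description of an operator $\hat\rho\ge0$ such that $|\langle\phi|\rho-\hat\rho|\phi\rangle|\le\epsilon$ for all $\phi\in\mathrm{MPS}(D)$ simultaneously* (Theorem 2).

**Result 2. (Agnostic tomography)** *The same number of copies suffices to achieve (1), with an output of bond dimension $O(D/\epsilon^2)$. Any algorithm needs $\Omega(ndD^2/\epsilon)$ copies when $n\ge8$ and $D\le d^{n/4}$* (Corollary 1 and Theorem 3).

**Result 3. (Proper learning)** *Any proper agnostic learner for a subset of $\mathrm{MPS}(D)$ can be made to use $O(ndD^2/\epsilon^6)$ copies, at a polynomial cost in time* (Corollary 2).

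**Result 4. (Matrix product operators)** *With $O(nd^2D^2/\epsilon^6)$ copies, $\hat\rho$ predicts to within $\epsilon$ every observable of bond dimension $D$ and unit Hilbert–Schmidt norm. This gives agnostic tomography of matrix product density operators in that norm* (Theorem 2 and Corollary 3).

Thus at fixed accuracy the copy complexity of polynomial-time agnostic tomography is $\Theta(ndD^2)$. We do not determine the optimal power of $\epsilon$.

Several ingredients have precedents. The bosonic encoding is a coherent form of the random purification channel [13], whose use in tomography is due to [14]. Gentle tomography appears in [15]. Our spectral shrinkage is that of the Frequent Directions sketch [16]. Compression relative to all states of small bond dimension is used in [5] and, with an error independent of $n$, in [8]. Comparing runs with and without one sample is standard in adaptive data analysis [17], and the telescoping in Appendix C is related to the quantum union bound [18]. The new step is to show that the shrinkage absorbs the back-action of the measurement.

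### 1.2. Structure of the paper

Section 2 reduces the problem to finding a sequential filter with small loss. Section 3 studies the measurement at one bond, and Section 4 analyses the sweep. Section 5 contains the learning results, and Section 6 specialises them to product states. The longer proofs are in the appendices.

## 2. Background and preliminary results

We write $\|\cdot\|$ for the vector or operator norm and $\|\cdot\|_2$ for the Hilbert–Schmidt norm. For $\omega\ge0$, $\|\omega\|_{(D)}$ is the sum of its $D$ largest eigenvalues, or of all of them if there are fewer.

### 2.1. Matrix product states and sequential filters

The set $\mathrm{MPS}(D)$ consists of the unit vectors in $(\mathbb C^d)^{\otimes n}$ with Schmidt rank at most $D$ across each cut of the chain. The set $\mathrm{MPO}(D)$ consists of the operators with operator Schmidt rank at most $D$ across each cut. A periodic MPS of bond dimension $D$ belongs to $\mathrm{MPS}(D^2)$.

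Until Section 5 we work with a chain of $\ell$ qubits and a *profile* of positive integers $D_0,\dots,D_\ell$, where $D_0=D_\ell=1$. A vector or operator *has this profile* if its Schmidt rank across the cut after qubit $k$ is at most $D_k$ for every $k$.

**Definition 1 (Sequential filter).** A sequential filter is a list of contractions

$$
F_k:\mathbb C^{m_k}=\mathbb C^{R_{k-1}}\otimes\mathbb C^2\to\mathbb C^{R_k},\qquad k=1,\dots,\ell,\quad R_0=1,
$$

each extended by the identity on the later qubits. Put

$$
F_{<k}=F_{k-1}\cdots F_1,\quad F=F_\ell\cdots F_1,\quad P=F^*F,\quad \Lambda_k=(1-F_k^*F_k)^{1/2}.
$$

For a state $\rho$, the part rejected at step $k$ and the *loss* of the filter are

$$
\omega_k=\mathrm{Tr}_{>k}\big(\Lambda_kF_{<k}\,\rho\,F_{<k}^*\Lambda_k\big),\qquad \Gamma=\sum_{k=1}^\ell\|\omega_k\|_{(D_k)}.
$$

**Lemma 1 (Small loss preserves all tests).** *For every unit vector $\phi$ and every operator $O$ with the given profile,*

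$$
|\langle\phi|\rho-P\rho P|\phi\rangle|\le2\sqrt\Gamma,\qquad |\mathrm{Tr}\,O^*(\rho-P\rho P)|\le2\sqrt{2\Gamma}\,\|O\|_2 .
$$

The proof is in Appendix A.

If $\rho$ were known, a good filter would be easy to find. Take $R_k=KD_k$ and lower every eigenvalue of the current marginal by its $(R_k+1)$-st eigenvalue, stopping at zero. Then $\|\omega_k\|_{(D_k)}\le\mathrm{Tr}\,\omega_k/K$. Since $\sum_k\mathrm{Tr}\,\omega_k\le1$, this gives $\Gamma\le1/K$. Our algorithm imitates this construction using measured marginals.

### 2.2. Permutations and bosonic modes

We use the following standard facts [19, 20]. Schur–Weyl duality gives $(\mathbb C^m)^{\otimes M}=\bigoplus_\mu\mathcal U_\mu\otimes\mathcal S_\mu$, where $\mu$ ranges over Young diagrams with $M$ boxes and at most $m$ rows. Write $c(\square)$ for the column minus the row of a box.

- **(S1)** The restriction of $\mathcal S_\mu$ to $S_{M-1}$ is $\bigoplus_\square\mathcal S_{\mu-\square}$, summed over removable boxes without multiplicity. The element $\sum_{j<M}(j\,M)$ acts on each summand as $c(\square)$.
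- **(S2)** $\dim\mathcal U_\mu=\frac{\dim\mathcal S_\mu}{M!}\prod_{\square\in\mu}(m+c(\square))$.
- **(S3)** Each $\mathcal U_{\mu-\square}$ occurs in $\mathcal U_\mu\otimes\overline{\mathbb C^m}$.

In particular, the commuting operators $J_j=m+\sum_{l<j}(l\,j)$ satisfy $J_j\ge1$.

Let $\gamma$ be the law of an $m\times m$ matrix $G$ with independent standard complex Gaussian entries, $\mathbb E|G_{i\alpha}|^2=1$. We realise the Fock space $\mathcal F$ of $m^2$ modes as the closure in $L^2(\gamma)$ of the polynomials in $\overline G$. Creation operators multiply by $\overline G_{i\alpha}$, and annihilation operators are the derivatives $\partial/\partial\overline G_{i\alpha}$. Heterodyning a vector $f$ gives the outcome $G$ with density $|f(G)|^2$ relative to $\gamma$.

## 3. The gauge-averaged heterodyne measurement

For $M\ge0$ registers of dimension $m$, define

$$
\Omega_M=\int(GG^*)^{\otimes M}\,d\gamma,\qquad A^{(M)}_G=(G^*)^{\otimes M}\,\Omega_M^{-1/2}.
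$$

Since $\int A_G^{(M)*}A_G^{(M)}d\gamma=1$, these are the Kraus operators of a permutation-covariant instrument. It returns a matrix $G$ together with all $M$ registers. We write $G=U|G|$ for the polar decomposition; $U$ is unitary.

On the input $\sigma^{\otimes M}$ the outcome density is

$$
\frac1{M!}\int_{U(m)}|\mathrm{Tr}(G^*\sigma^{1/2}u)|^{2M}\,du .
$$

This is the heterodyne density of the $M$-particle component of a coherent state with amplitude $\sigma^{1/2}u$, averaged over the gauge $u$. We use this formula only as motivation, because after the first bond our registers are no longer independent.

Let $\mathsf b$ be multiplication by $G^*$ on $\mathcal F\otimes\mathbb C^m$. It is injective and raises the polynomial degree by one, so the isometry $V=\mathsf b(\mathsf b^*\mathsf b)^{-1/2}$ is defined degree by degree.

**Proposition 1 (Realisation as a quantum Markov chain).** *One has $\Omega_M=J_1\cdots J_M$. If the memory $\mathcal F$ starts in the vacuum and interacts with the $M$ registers in turn through $V$, an input $v$ is mapped to the function $G\mapsto A_G^{(M)}v$. Heterodyning the memory therefore implements the instrument. At every step the state lies in a spectral subspace on which $\mathsf b^*\mathsf b\ge1$.*

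Next we compare two treatments of an additional register, labelled $0$. It may take part in the measurement, or it may only be rotated into the selected gauge. These correspond to the isometries into $L^2(\gamma)\otimes(\mathbb C^m)^{\otimes(M+1)}$ given by

$$
T=A_G^{(M+1)},\qquad T'=A_G^{(M)}\otimes U^*.
$$

Put $J=m+\sum_{j=1}^M(0\,j)$ and $W=m(J+m)^{-1}$. A subscript $0$ indicates action on the additional register.

**Lemma 2 (Effect of one more copy).**

1. *The operator $B=T'^*T$ is self-adjoint, and $0\le1-B\le W$.*
2. *$T'^*\big[m(G^*G+m)^{-1}\big]_0T'\ge W$.*
3. *If $J_{(j)}$ is defined like $J$ with register $j$ distinguished, then $\sum_{j=0}^MJ_{(j)}^{-1}\le m$.*

The first two parts show that the back-action is dominated by a quantity which can be computed from the outcome. The last lemma shows that $G^*G$ describes the registers after the measurement. For a matrix $H$, write $\mathsf n(H)=\sum_{j=1}^MH_j$.

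**Lemma 3 (Occupation numbers).** *Let $0\le H(G)\le1$ be measurable, and let $v$ be a vector of the $M$ registers and an auxiliary system. Define*

$$
\mathcal N=\int\langle A_Gv|\mathsf n(H)|A_Gv\rangle\,d\gamma,\qquad \mathcal Z=\int\mathrm{Tr}(GHG^*)\,\|A_Gv\|^2\,d\gamma .
$$

*Then $|\mathcal N-\mathcal Z|\le\frac12\mathcal Z+\frac12m^2\|v\|^2$.*

These three statements are proved in Appendix B.

## 4. The sweep

Fix an integer $K\ge1$. Set $R_k=KD_k$ for $k\ge1$, $m_k=2R_{k-1}$ and $\Sigma=\sum_km_k^2$.

**Definition 2 (The sweep).** Start with $N$ copies of $\rho$, all *active*. For $k=1,\dots,\ell$, each active copy has a register $\mathbb C^{m_k}$ consisting of its current bond and qubit $k$. Perform the following stages.

1. Apply the instrument of Section 3 to the active registers, obtaining $G_k=U_k|G_k|$.
2. Let $s_k$ be the $(R_k+1)$-st largest eigenvalue of $G_k^*G_k$, or zero if $R_k\ge m_k$. Put
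$$
t_k=\max\{s_k,m_k\},\qquad L_k=\min\{1,\ t_k(G_k^*G_k)^{-1}\}^{1/2},
$$
where the minimum is taken on eigenvalues. The rank of $1-L_k^2$ is at most $R_k$. Choose, in any measurable way, $C_k:\mathbb C^{m_k}\to\mathbb C^{R_k}$ with $C_k^*C_k=1-L_k^2$.
3. Apply the instrument with Kraus operators $C_k$ and $L_k$ to each active register separately. Discard the copies with outcome $L_k$.
4. Record $F_k=C_kU_k^*$.

**Theorem 1 (Loss of the measured filter).** *For every state $\rho$, the recorded filter satisfies*

$$
\mathbb E\,\Gamma\ \le\ \frac6K+\frac{35\,\Sigma}{N+1}.
$$

Here $\Gamma$ is the loss on the true state $\rho$, not on the disturbed copies. The proof, in Appendix C, compares the sweep with one in which a further copy takes part. The floor $t_k\ge m_k$ makes the filter remove the difference between the two runs quickly enough to prevent coherent accumulation.

**Proposition 2 (Efficient implementation).** *For every $\eta>0$ there is a quantum algorithm, running in time polynomial in $N,\Sigma,K,1/\eta$, that outputs a sequential filter $\tilde F$. It can be coupled with a run of the sweep so that $\|\tilde F-F\|\le\eta$ with probability at least $1-\eta$.*

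The proof is in Appendix D.

## 5. Learning results

We return to $n$ qudits of dimension $d\ge2$, and let $0<\epsilon<1$.

**Theorem 2 (Uniform approximation).** *There is an algorithm with running time $\mathrm{poly}(n,d,D,1/\epsilon)$ which uses $O(ndD^2/\epsilon^6)$ copies of an arbitrary state $\rho$. For some $K=O(\epsilon^{-2})$, it outputs a contraction $F:(\mathbb C^d)^{\otimes n}\to\mathbb C^K$ in matrix product form with bond dimension $KD$, and a matrix $\hat\tau\ge0$ with $\mathrm{Tr}\,\hat\tau\le1$. With probability at least $3/4$, writing $P=F^*F$,*

$$
\|\hat\tau-F\rho F^*\|_2\le\epsilon/4, \tag{2}
$$

$$
|\langle\phi|\rho-P\rho P|\phi\rangle|\le\epsilon/2\qquad\text{for all }\phi\in\mathrm{MPS}(D). \tag{3}
$$

*With $O(nd^2D^2/\epsilon^6)$ copies, (3) can be replaced by*

$$
|\mathrm{Tr}\,O^*(\rho-P\rho P)|\le\tfrac\epsilon2\|O\|_2\qquad\text{for all }O\in\mathrm{MPO}(D). \tag{4}
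$$

*Consequently $\hat\rho=F^*\hat\tau F$ predicts all these fidelities to within $\epsilon$, or all these expectations to within $\epsilon\|O\|_2$.*

*Proof.* Embed each qudit in $q=\lceil\log_2d\rceil$ qubits. Consider the cut after the $j$-th qubit of a qudit. Across it, elements of $\mathrm{MPS}(D)$ have Schmidt rank at most $D2^{\min(j,q-j)}$, and elements of $\mathrm{MPO}(D)$ have rank at most $D4^{\min(j,q-j)}$. Use the corresponding profile, with $D_0=D_\ell=1$. Summing geometric series gives $\Sigma=O(K^2ndD^2)$ in the first case and $\Sigma=O(K^2nd^2D^2)$ in the second.

Let $K$ be the least power of two with $K\ge2^{14}/\epsilon^2$, and take $N=K\Sigma$. Theorem 1 gives $\mathbb E\,\Gamma\le41/K$. With probability at least $0.9$ we therefore have $2\sqrt{2\Gamma}\le0.45\epsilon$.

Implement the sweep by Proposition 2 with $\eta=\epsilon/100$. Replacing $F$ by $\tilde F$ changes $P\rho P$ by at most $4\eta$ in trace norm, so Lemma 1 gives (3) or (4). Rename the implemented filter $F$, group its factors by qudits and restrict it to the embedded space. These operations preserve the bounds.

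It remains to estimate $\tau=F\rho F^*$. Pass a fresh copy through the filter. If it is rejected, record zero. Otherwise measure it in a random Clifford basis and record $(K+1)|v\rangle\langle v|-1$, where $v$ is the outcome vector. By the 2-design property [4], the record has mean $\tau$. Its squared Hilbert–Schmidt norm is at most $2K^2$. The average of $\lceil320K^2/\epsilon^2\rceil=O(\epsilon^{-6})$ records thus satisfies (2) with probability at least $0.9$.

Project this average in Hilbert–Schmidt norm onto the convex set $\{\tau'\ge0:\mathrm{Tr}\,\tau'\le1\}$, which cannot increase its error. The total failure probability is below $1/4$. The last assertion follows from $\|\hat\rho-P\rho P\|_2\le\|\hat\tau-\tau\|_2$. ∎

Taking the median prediction of $O(\log(1/\delta))$ independent runs raises the probability of uniform accuracy to $1-\delta$.

**Corollary 1 (Agnostic tomography).** *In polynomial time, using $O(ndD^2/\epsilon^6)$ copies, one can find $\hat\psi\in\mathrm{MPS}(O(D/\epsilon^2))$ which satisfies (1) with probability at least $3/4$.*

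*Proof.* Let $u$ be a unit top eigenvector of $\hat\tau$. Output $\hat\psi=F^*u/\|F^*u\|$, or any product state if $F^*u=0$. Since $F$ is a contraction, every $\phi\in\mathrm{MPS}(D)$ satisfies

$$
\langle\hat\psi|\rho|\hat\psi\rangle\ge\langle u|\tau|u\rangle\ge\|\tau\|-\frac\epsilon2\ge\langle\phi|P\rho P|\phi\rangle-\frac\epsilon2\ge\langle\phi|\rho|\phi\rangle-\epsilon .\qquad∎
$$

**Corollary 2 (Reducing the copies of a proper learner).** *Let $\mathcal C\subseteq\mathrm{MPS}(D)$ have a proper agnostic learner with error $\epsilon$, time $\mathcal T$ and success probability at least $0.9$. Then $\mathcal C$ has a proper agnostic learner with error $3\epsilon$ and success probability at least $2/3$, using $O(ndD^2/\epsilon^6)$ copies and time $\mathrm{poly}(\mathcal T,n,d,D,1/\epsilon)$.*

*Proof.* The state $\rho'=\hat\rho+(1-\mathrm{Tr}\,\hat\rho)\,1/d^n$ is a known mixture of the maximally mixed state and at most $K$ matrix product states. It can be prepared efficiently by sequential circuits [21]. Run the given learner on prepared copies of $\rho'$, with total preparation error below $0.005$. The added multiple of the identity shifts all fidelities equally. Theorem 2 then shows that an $\epsilon$-optimal element of $\mathcal C$ for $\rho'$ is $3\epsilon$-optimal for $\rho$. ∎

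This applies in particular to the proper MPS learner of [8].

**Corollary 3 (Matrix product density operators).** *In polynomial time, using $O(nd^2D^2/\epsilon^{12})$ copies, one can find a matrix product description of $\hat\rho\ge0$ such that, with probability at least $3/4$,*

$$
\|\hat\rho-\rho\|_2\le\inf_{\sigma\in\mathrm{MPO}(D)}\|\sigma-\rho\|_2+\epsilon .
$$

*Proof.* Apply (2) and (4) with accuracy $\epsilon^2/4$. Rescaling $\sigma$ optimally, we may assume $\|\sigma\|_2\le\|\rho\|_2\le1$. The map $X\mapsto PXP$ is a positive contraction of Hilbert–Schmidt space. Hence $z=\|\rho-P\rho P\|_2$ satisfies

$$
z^2\le\mathrm{Tr}\,\rho(\rho-P\rho P)\le\|\rho-\sigma\|_2\,z+\epsilon^2/8 .
$$

It follows that $z\le\|\rho-\sigma\|_2+\epsilon/2$, and (2) completes the proof. ∎

The dependence on $n,d,D$ in Corollary 1 cannot be improved, even with unlimited time and an unrestricted output vector.

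**Theorem 3 (Lower bound).** *Let $n\ge8$, $D\le d^{n/4}$ and $\epsilon\le1/4$. Any measurement of $N$ copies that achieves (1) with probability at least $2/3$ for every $\rho$ has*

$$
N\ge\Big\lfloor\frac1{4\epsilon}\Big\rfloor\Big(\frac{ndD^2}8-1\Big).
$$

The proof is in Appendix E.

## 6. The case of product states

Take $d=2$ and $D=1$. Every measured register then has dimension at most $2K$, so $\Sigma\le4K^2n$ and the sweep uses at most $4K^3n$ copies. The memory at each bond has at most $4K^2$ modes, independently of $n$.

The proper learner of [5] for the closest product state uses $n^{\mathrm{poly}(1/\epsilon)}$ copies and time. Corollary 2 reduces its copy count to $O(n/\epsilon^6)$ while keeping time $n^{\mathrm{poly}(1/\epsilon)}$. The same reduction applies to the later learner of [10]. No promise on the optimal fidelity is needed.

## 7. Conclusions and outlook

At fixed accuracy, an arbitrary state can be learned in polynomial time as well as its best matrix product approximation, from a number of copies proportional to the number of parameters of that approximation. The gauge-averaged coherent state model makes this possible: its heterodyne measurement has a back-action small enough to be absorbed by the compression itself.

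Two questions remain. The optimal power of $1/\epsilon$ for polynomial-time algorithms lies between $1$ and $6$. Also, the sweep measures many copies jointly, and we do not know whether single-copy measurements can achieve the same bounds efficiently.

## Appendix A. Proof of Lemma 1

Write $\kappa_k=\|\omega_k\|_{(D_k)}$. Telescoping gives

$$
1-P=\sum_kF_{<k}^*\Lambda_k^2F_{<k}. \tag{5}
$$

**Vectors.** Put $\phi_k=\Lambda_kF_{<k}\phi$. By (5), $\sum_k\|\phi_k\|^2\le1$. The vector $\phi_k$ has Schmidt rank at most $D_k$ across cut $k$. Thus $|\phi_k\rangle\langle\phi_k|\le\|\phi_k\|^2\,Q\otimes1$ for a projection $Q$ of rank at most $D_k$, and

$$
\|\rho^{1/2}F_{<k}^*\Lambda_k\phi_k\|^2\le\|\phi_k\|^2\,\mathrm{Tr}(Q\omega_k)\le\|\phi_k\|^2\kappa_k .
$$

Equation (5) and the Cauchy–Schwarz inequality give $\|\rho^{1/2}(1-P)\phi\|\le\sqrt\Gamma$. Both $\|\rho^{1/2}\phi\|$ and $\|\rho^{1/2}P\phi\|$ are at most one, so their squares differ by at most $2\sqrt\Gamma$.

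**Operators.** Let $Z$ be a contraction, and put $O_k=\Lambda_kF_{<k}O$ and $\Theta_k=\Lambda_kF_{<k}\rho^{1/2}$. Then

$$
\sum_k\|O_k\|_2^2\le\|O\|_2^2,\qquad \mathrm{Tr}\,O^*(1-P)\rho Z=\sum_k\mathrm{Tr}\,O_k^*\Theta_k\rho^{1/2}Z .
$$

Let $Q$ project onto $\min(D_k,m_k)$ top eigenvectors of $\omega_k$. The contribution of $QO_k$ to the $k$-th term has modulus at most

$$
\|QO_k\|_2\,\|Q\Theta_k\|_2=\|QO_k\|_2\sqrt{\kappa_k}.
$$

For the remaining part, take an operator Schmidt decomposition $(1-Q)O_k=\sum_{a\le D_k}c_aX_a\otimes Y_a$, with $c_a\ge0$, $\|X_a\|_2=\|Y_a\|_2=1$ and $QX_a=0$. On the range of $1-Q$ we have $\omega_k\le\kappa_k/D_k$. By cyclicity and Cauchy–Schwarz,

$$
|\mathrm{Tr}(X_a^*\otimes Y_a^*)\Theta_k\rho^{1/2}Z|\le\|(X_a^*\otimes1)\Theta_k\|_2\,\|\rho^{1/2}Z(1\otimes Y_a^*)\|_2\le\sqrt{\kappa_k/D_k}.
$$

Since $\sum_ac_a\le\sqrt{D_k}\,\|(1-Q)O_k\|_2$, the whole $k$-th term is bounded by $\sqrt{2\kappa_k}\,\|O_k\|_2$. Summing gives

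$$
|\mathrm{Tr}\,O^*(1-P)\rho Z|\le\sqrt{2\Gamma}\,\|O\|_2 .
$$

Finally, write $\rho-P\rho P=(1-P)\rho+P\rho(1-P)$. Apply the bound to $(O,Z)=(O,1)$ for the first term. For the second, take the complex conjugate and apply it to $(O^*,P)$. ∎

## Appendix B. Proofs of the results in Section 3

**Proof of Proposition 1.** Define $(g_jv)(G)=(G^*)^{\otimes j}v$. Then $g_j^*g_j=\Omega_j$ and $g_j=\mathsf b_j(g_{j-1}\otimes1)$, where $\mathsf b_j$ acts on the memory and register $j$. The adjoint is

$$
\mathsf b_j^*=\sum_{i,\alpha}\frac{\partial}{\partial\overline G_{i\alpha}}\otimes(|i\rangle\langle\alpha|)_j .
$$

Apply it to $g_j$ using the product rule. Differentiating the $j$-th factor gives $m$, and differentiating the $l$-th factor, for $l<j$, gives the transposition $(l\,j)$. Therefore

$$
\mathsf b_j^*\mathsf b_j(g_{j-1}\otimes1)=(g_{j-1}\otimes1)J_j .
$$

Multiplying by $g_{j-1}^*\otimes1$ shows that $\Omega_j=\Omega_{j-1}J_j$. The same identity shows that the range of $g_{j-1}\otimes1$ is invariant under $\mathsf b_j^*\mathsf b_j$, with spectrum at least one there. It also gives

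$$
V_j(g_{j-1}\Omega_{j-1}^{-1/2}\otimes1)=g_jJ_j^{-1/2}\Omega_{j-1}^{-1/2}=g_j\Omega_j^{-1/2}.
$$

Induction on $j$ completes the proof. ∎

**Proof of Lemma 2.** Let $\mathcal A$ be the commutant of $U(m)\times S_M$ on the $M+1$ registers, where $S_M$ fixes register $0$. By (S1), $\mathcal A$ is commutative. It contains $J$ and $\Omega_M$. For a measurable function $g$ of polynomial growth, define

$$
\Phi(g)=T'^*g(G^*G)_0T'=\Omega_M^{-1/2}\Big(\int(GG^*)^{\otimes M}\otimes g(GG^*)\,d\gamma\Big)\Omega_M^{-1/2}.
$$

Unitary invariance of $\gamma$ implies $\Phi(g)\in\mathcal A$. The map $\Phi$ is positive and unital. On each minimal projection of $\mathcal A$ it is therefore the expectation of $g(s)$ for some random variable $s\ge0$.

Proposition 1 gives $\Phi(s)=J$. For the second moment, add a register $0'$ and use $\mathrm{Tr}_{0'}[(X\otimes X)(0\,0')]=X^2$:

$$
\int(GG^*)^{\otimes M}\otimes(GG^*)^2d\gamma
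=\Omega_{M+1}\,\mathrm{Tr}_{0'}\Big[\Big(m+\sum_{j=0}^M(j\,0')\Big)(0\,0')\Big]
=\Omega_{M+1}(J+m).
$$

Thus $\Phi(s^2)=J(J+m)$.

Since $G^*=|G|U^*$ and $\Omega_{M+1}=\Omega_MJ$, we have $T=|G|_0T'J^{-1/2}$. Consequently $B=\Phi(\sqrt s)J^{-1/2}$, which is self-adjoint. Jensen's inequality gives $B\le1$. Hölder's inequality $\mathbb Es\le(\mathbb E\sqrt s)^{2/3}(\mathbb Es^2)^{1/3}$ gives

$$
B\ge\big(J(J+m)^{-1}\big)^{1/2}\ge1-W.
$$

This proves part 1. Part 2 is Jensen's inequality for the convex function $s\mapsto m/(s+m)$.

For part 3, the sum is a scalar on each isotypic component $\mu$ of the $M+1$ registers. By (S1)–(S3), its value is

$$
\sum_\square\frac{(M+1)\dim\mathcal S_{\mu-\square}}{(m+c(\square))\dim\mathcal S_\mu}
=\sum_\square\frac{\dim\mathcal U_{\mu-\square}}{\dim\mathcal U_\mu}\le m .\qquad∎
$$

**Proof of Lemma 3.** The function $f(G)=A_Gv$ is a polynomial in $\overline G$. Put $\partial_{i\alpha}=\partial/\partial\overline G_{i\alpha}-G_{i\alpha}$. The product rule for $(G^*)^{\otimes M}$ gives the pointwise identity

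$$
\big(\mathsf n(H)-\mathrm{Tr}(GHG^*)\big)f=\sum_{i,\alpha}(HG^*)_{\alpha i}\,\partial_{i\alpha}f .
$$

No derivative of $H$ occurs here.

The adjoint of $\partial_{i\alpha}$ in $L^2(\gamma)$ is $-\partial/\partial G_{i\alpha}$. As $f$ is antiholomorphic, $\partial_{i\alpha}^*\partial_{i\alpha}f=f$. Hence

$$
\sum_{i,\alpha}\int\|\partial_{i\alpha}f\|^2d\gamma=m^2\|v\|^2 .
$$

Also $\|HG^*\|_2^2\le\mathrm{Tr}(GHG^*)$, because $H^2\le H$. Cauchy–Schwarz now gives

$$
|\mathcal N-\mathcal Z|\le m\|v\|\sqrt{\mathcal Z}\le\tfrac12\mathcal Z+\tfrac12m^2\|v\|^2 .\qquad∎
$$

## Appendix C. Proof of Theorem 1

**Step 1. Two runs.** Let $\psi$ purify $\rho$; the purifying systems are never touched. We represent stage 3 by the isometry $v\mapsto C_kv\oplus L_kv$. Discarded copies are retained in orthogonal summands that record the step of discarding, and are never acted on again.

The space of all copies is then an orthogonal sum over active sets. On each summand, stage 1 acts by $A_G$ on the active registers. After $k$ steps, a run is described by a vector-valued function of $G_1,\dots,G_k$. Its squared norm is the density of these outcomes relative to the product Gaussian measure. Norms below include integration over the outcomes.

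Let $\Xi_k$ describe the sweep on copies $1,\dots,N$. Let $\Psi_k$ describe the sweep on copies $0,\dots,N$, with the same rule for choosing $C_k$. For every value of the outcomes, $\Psi_k$ is invariant under permutations of its $N+1$ copies. Let $x_k$ be its component in which copy $0$ is active, and set

$$
y_k=\Xi_k\otimes F_k\cdots F_1\psi,\qquad e_k=x_k-y_k .
$$

Thus $e_0=0$.

Fix $k$. Drop the index from $m,R,D,G,L,C,s,t$, and write $x,y,e$ for $x_{k-1},y_{k-1},e_{k-1}$. On the subspace where copy $0$ is active, define $T,T',B,J,W$ as the direct sums of the operators of Section 3 over the active subsets of $\{1,\dots,N\}$. Put

$$
u_k=Tx-T'y=(T-T')x+T'e .
$$

The vector $e_k$ is obtained from $u_k$ by applying $C$ to copy $0$ and isometries to all other copies. Therefore

$$
\|e_k\|^2=\|u_k\|^2-\|L_0u_k\|^2, \tag{6}
$$

where $L_0$ denotes $L$ acting on copy $0$.

**Step 2. The filter absorbs the back-action.** Put $w=\langle x|W|x\rangle$. Permutation invariance of $\Psi_{k-1}$ and Lemma 2(3) imply $(N+1)\langle x|J^{-1}|x\rangle\le m$. Hence

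$$
w\le\frac{m^2}{N+1}. \tag{7}
$$

By Lemma 2(1), $\|(T-T')x\|^2=2\langle x|1-B|x\rangle\le2w$. Since $T'^*(T-T')=B-1$, the same lemma gives

$$
\|u_k\|^2\le\|e\|^2+2w+2\sqrt{w\,\langle e|W|e\rangle}\le\|e\|^2+6w+\tfrac14\langle e|W|e\rangle . \tag{8}
$$

The floor $t\ge m$ ensures that $L^2\ge m(G^*G+m)^{-1}$. Lemma 2(2) therefore yields

$$
\langle e|W|e\rangle\le\|L_0T'e\|^2\le2\|L_0u_k\|^2+4w . \tag{9}
$$

Combining (6), (8) and (9), we obtain

$$
\|e_k\|^2+\tfrac12\|L_0u_k\|^2\le\|e_{k-1}\|^2+7w .
$$

Sum over $k$ and use (7) to get

$$
\sum_k\|(L_k)_0u_k\|^2\le\frac{14\,\Sigma}{N+1}. \tag{10}
$$

**Step 3. Loss in the symmetric run.** Let $Q$ be any projection of rank at most $D$ that depends measurably on $G_1,\dots,G_k$. Write $\tilde{\mathbb E}$ for expectation in the run with $N+1$ copies. Let $\nu_k$ be the expected number of copies that this run discards at step $k$, so that $\sum_k\nu_k\le N+1$.

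We apply Lemma 3 for each active set and each history of earlier outcomes, and then sum and integrate. For $H=L^2$, the quantity $\mathcal N$ becomes $\nu_k$. The eigenvalues of $LG^*GL$ are those of $G^*G$ capped at $t$, so $\mathrm{Tr}(GL^2G^*)\ge Rs$. Thus

$$
R\,\tilde{\mathbb E}s\le2\nu_k+m^2 . \tag{11}
$$

For $H=LQL$, permutation invariance shows that $\mathcal N$ becomes $(N+1)\|(QL)_0Tx\|^2$. Moreover,

$$
\mathrm{Tr}(GLQLG^*)\le t\,\mathrm{rank}\,Q\le Ds+m^2 .
$$

Using Lemma 3, (11) and $R=KD$, we obtain

$$
(N+1)\|(QL)_0Tx\|^2\le\frac32\Big(\frac{2\nu_k+m^2}K+m^2\Big)+\frac{m^2}2\le\frac{3\nu_k}K+\frac72m^2 . \tag{12}
$$

**Step 4. Loss on the true state.** We have $\Lambda_k=U_kLU_k^*$. Choose $Q$ to project onto $\min(D,m)$ top eigenvectors of $U_k^*\omega_kU_k$. It depends only on $\rho$ and $G_1,\dots,G_k$, so Step 3 applies.

In $T'y$, copy $0$ is an independent copy of $\psi$ to which $U_k^*F_{<k}$ has been applied. The other factor gives the outcome density of the actual run. Consequently

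$$
\mathbb E\|\omega_k\|_{(D_k)}=\|(QL)_0T'y\|^2\le2\|(QL)_0Tx\|^2+2\|L_0u_k\|^2 .
$$

Summing over $k$ with (10) and (12) gives

$$
\mathbb E\,\Gamma\le\frac6K+\frac{7\Sigma}{N+1}+\frac{28\Sigma}{N+1}.\qquad∎
$$

## Appendix D. Proof of Proposition 2

We use two results from [22, Lemma 48 and Theorem 26]. First, suppose a matrix $X$ has at most $m$ nonzero entries in each row and column, with efficiently computable positions and values of modulus at most $a$. Then $X/(ma)$ has an efficient block encoding. Second, the polar isometry of a block-encoded matrix can be implemented to accuracy $\eta'$ on the subspace of singular values at least $\delta$, using $O(\delta^{-1}\log(1/\eta'))$ calls to the encoding.

**The Markov chain.** With $1\le M\le N$ active copies, the memory contains at most $M$ particles. It can be stored in the occupation basis using $O(m^2\log(M+1))$ qubits. In that basis,

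$$
\mathsf b\,|\mathbf n,i\rangle=\sum_\alpha\sqrt{n_{i\alpha}+1}\,|\mathbf n+\mathbf e_{i\alpha},\alpha\rangle .
$$

This matrix has at most $m$ nonzero entries in each row and column, each at most $\sqrt M$. By Proposition 1, the relevant singular values are at least one. Each application of $V$ can therefore be implemented in polynomial time with inverse polynomial error.

**Heterodyning.** For each mode, cover the disc of radius $b$ by squares of side $\xi\le1$, and add one overflow outcome. The resulting measurement acts on a space of dimension $M+1$ and has $O((b/\xi+1)^2)$ outcomes. Its Naimark dilation can be computed and compiled in polynomial time. Its effect on the copies is that of measuring $G$ exactly and retaining only a rounded value $\tilde G$.

The outcome density is homogeneous of degree $2M$, so $\mathbb E\|G\|_2^2=M+m^2$ for every input. The probability of any overflow in the sweep is thus at most $(\ell N+\Sigma)/b^2$. We abort in that event.

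**Rounding.** Compute $\tilde C$ and $\tilde U$ from $\tilde G$. The threshold $t$ is 1-Lipschitz in $G^*G$, and $t\ge m$. Hence $1-L^2$ is a 2-Lipschitz function of $G^*G$ in Hilbert–Schmidt norm. By Uhlmann's theorem and the Powers–Størmer inequality, there is a choice of $C$ for the exact $G$ such that

$$
\|C-\tilde C\|_2^2\le\|C^*C-\tilde C^*\tilde C\|_1\le\mathrm{poly}(m,b)\,\xi .
$$

This choice can be made measurably, and we use it in the ideal sweep. The channels applied to one copy in stage 3 then differ by $O(\|C-\tilde C\|)$ in diamond norm. Summing over copies and steps bounds the total variation distance between the two laws of $(G_1,\dots,G_\ell)$.

Finally, $\tilde C$ vanishes where $\tilde G^*\tilde G\le1$. Therefore

$$
\|\tilde C(\tilde U^*-U^*)\|\le\big\||\tilde G|(\tilde U^*-U^*)\big\|\le\|\tilde G-G\|+\|\tilde G^*\tilde G-G^*G\|^{1/2}.
$$

Thus, when the exact outcomes of the two runs agree and there is no overflow, the recorded contractions differ by at most $\mathrm{poly}(m,b)\sqrt\xi$ at each step. Their products differ by at most the sum of these errors. Choosing $b$ polynomially large, and then $\xi$ and the numerical and circuit errors inverse polynomially small, proves the proposition. ∎

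## Appendix E. Proof of Theorem 3

We restrict to pure inputs in $\mathrm{MPS}(D)$, for which the maximum in (1) is one. Their rays form an irreducible projective variety $X$: the rank conditions are algebraic, and the corresponding cone is the image of the polynomial map that contracts the tensors. Let $\Delta$ be its complex dimension.

**Dimension.** Put $r_k=\min(D,d^k,d^{n-k})$. For each $k$, a sum of $r_k$ suitable product vectors has Schmidt rank $r_k$ across cut $k$. By irreducibility, some state in $X$ attains all these ranks.

Write this state in canonical form with isometries $V_k:\mathbb C^{r_k}\to\mathbb C^{r_{k-1}}\otimes\mathbb C^d$. As in [12, 23], consider the perturbations $\dot V_k$ with $V_k^*\dot V_k=0$. The resulting tangent vectors are orthogonal to the state, and orthogonal to each other for different $k$. Their squared norms are $\mathrm{Tr}(\rho_k\dot V_k^*\dot V_k)$, where the bond states $\rho_k$ are faithful. Hence

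$$
\Delta\ge\sum_kr_k(dr_{k-1}-r_k)\ge(n/2-2)(d-1)D^2\ge ndD^2/8 .
$$

**An integral inequality.** Integrate over $X$ with respect to Fubini–Study volume. For a vector $\Phi$ of $N$ copies and a unit vector $\chi$, put

$$
p(\psi)=|\langle\Phi|\psi^{\otimes N}\rangle|^2,\qquad f(\psi)=|\langle\chi|\psi\rangle|^2 .
$$

We claim that

$$
\int pf\le\frac{N+1}{N+1+\Delta}\int p . \tag{13}
$$

We may assume that neither function vanishes identically on $X$. At a regular point $\psi$, choose holomorphic coordinates whose tangent vectors $e_1,\dots,e_\Delta$ are orthonormal and orthogonal to $\psi$. In these coordinates the Kähler Laplacian at that point is $\mathcal L=\sum_j\partial_j\bar\partial_j$.

Away from zeros, $\mathcal L\log p=-N\Delta$ and $\mathcal L\log f=-\Delta$. With $a=\partial\log p$ and $b=\partial\log f$, it follows that

$$
\mathcal Lp=p(|a|^2-N\Delta),\qquad \mathcal Lf=f(|b|^2-\Delta),\qquad f|b|^2=\sum_j|\langle\chi|e_j\rangle|^2\le1-f .
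$$

Stokes' theorem holds on a projective variety for forms that are smooth on the ambient space [24, Chapter 0]. Since $p$ and $f$ are smooth there,

$$
\int f\mathcal Lp=\int p\,\mathcal Lf=-\mathrm{Re}\int pf\,\langle a,b\rangle .
$$

Substituting these identities gives

$$
0\le\int pf\,|a-Nb|^2=(N+1)^2\int pf|b|^2-(N+1)\Delta\int pf .
$$

Therefore $(N+1)\int p(1-f)\ge\Delta\int pf$, which is (13).

**Conclusion.** Draw the input from the normalised volume measure, and decompose the learner's POVM density into rank-one terms. Apply (13) to $\Phi\otimes\chi^{\otimes j}$ for $j=0,\dots,k-1$, where $\chi$ is the output, and integrate over outcomes. The output fidelity satisfies

$$
\mathbb Ef^k\le\prod_{j=1}^k\frac{N+j}{N+j+\Delta}\le\Big(1+\frac{k\Delta}{N+k}\Big)^{-1}.
$$

For $k=\lfloor1/(4\epsilon)\rfloor$, the learning guarantee gives $\mathbb Ef^k\ge\frac23(1-k\epsilon)\ge\frac12$. Hence $N\ge k(\Delta-1)$. ∎
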